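\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Calder\'on problem in Lipschitz geometries]{The Calder\'on problem in transversally anisotropic geometries with Lipschitz metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

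\begin{abstract}
We study the Calder\'on problem on manifolds of dimension $n\geq3$ that embed conformally in the product of a line and an arbitrary compact manifold. Both the transversal metric and the conformal factor are only assumed to be Lipschitz. We show that the Dirichlet-to-Neumann map determines the metric in its conformal class, and that Cauchy data determine a complex potential in $L^p$, where $p=n/2$ if $n\leq6$ and $p=2n/3-1$ otherwise. Geodesics may branch at this regularity, and no ray transform is used. Instead, $L^p$ Carleman estimates and a removable singularity theorem show that the operator matching solutions with equal Cauchy data is local and of order zero.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

This paper concerns inverse boundary value problems for Riemannian metrics having just one bounded derivative. Calder\'on \cite{C} asked whether the conductivity of a body can be found from voltages and currents measured on its surface. For an anisotropic body of dimension $n\geq3$, the question is whether a metric $g$ on a compact manifold $M$ is determined by the Dirichlet-to-Neumann map (DN map) of $\Delta_g$. A closely related question is whether, for known $g$, boundary measurements for $-\Delta_g+q$ determine the potential $q$.

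We work in the geometries of \cite{DKSaU,DKLS}, with the smoothness assumption and all conditions on geodesics removed.

\begin{definition}
We call $(M,g)$ a \emph{Lipschitz CTA (conformally transversally anisotropic) manifold} if $M$ is the closure of a bounded Lipschitz domain in $\R\times M_0$ and $g=c(e\oplus g_0)$. Here $M_0$ is a closed connected smooth manifold of dimension $n-1\geq2$, $g_0$ is a Lipschitz metric on $M_0$, $e$ is the Euclidean metric on $\R$, and $c$ is a positive Lipschitz function on $M$.
\end{definition}

Transversal manifolds with boundary are included, since they embed in closed ones. For $q\in L^{n/2}(M)$ the Cauchy data set is
$$
C_{g,q}=\{(u|_{\partial M},\partial_\nu u)\,;\ u\in H^1(M),\ (-\Delta_g+q)u=0\},
$$
where $\partial_\nu u$ is the functional $\zeta|_{\partial M}\mapsto\int_M(\br{\dd u,\dd\zeta}_g+qu\zeta)\,\dd V_g$ on $H^{1/2}(\partial M)$. Unless $0$ is a Dirichlet eigenvalue, this set is the graph of the DN map. For $q=0$ the DN map is denoted by $\Lambda_g$. Our main results are the following.

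\begin{thm}\label{thm_potential}
Let $(M,g)$ be a Lipschitz CTA manifold and let $q_1,q_2\in L^p(M)$ be complex valued, where
$$
p=n/2\quad\text{if }3\leq n\leq6,\qquad p=2n/3-1\quad\text{if }n\geq7.
$$
If $C_{g,q_1}=C_{g,q_2}$, then $q_1=q_2$. When $g_0$ is of class $C^{1,1}$, one may take $p=n/2$ in every dimension.
\end{thm}

\begin{thm}\label{thm_conformal}
Let $(M,g)$ be a Lipschitz CTA manifold and let $\tilde c$ be a positive Lipschitz function on $M$. If $\Lambda_{\tilde cg}=\Lambda_g$, then $\tilde c=1$.
\end{thm}

For smooth $g$ and a simple transversal manifold, these results are due to Dos Santos Ferreira, Kenig, Salo and Uhlmann \cite{DKSaU} when the unknowns are smooth, and to Dos Santos Ferreira, Kenig and Salo \cite{DKSa} when $q_j\in L^{n/2}$. Simplicity was weakened to injectivity of the geodesic ray transform in \cite{DKLS}, and rough magnetic potentials were treated in \cite{KU}. These papers use complex geometrical optics solutions, following Sylvester and Uhlmann \cite{SU}. Recently the smooth anisotropic problem was solved on arbitrary manifolds \cite{O1}. Smooth potentials on arbitrary smooth manifolds were recovered by Chen, Jiang, Liu and Tao \cite{CJLT1}, and linearized problems were studied in \cite{L}. The metric is smooth in all of these works.

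For Euclidean $g$, Theorem \ref{thm_conformal} is the theorem of Caro and Rogers \cite{CR}, which followed work of Haberman and Tataru \cite{HT}. Still rougher scalar conductivities are now allowed in that case \cite{H,CJLT2}, although uniqueness fails for bounded measurable ones \cite{O2}. To our knowledge, the theorems above are new for Lipschitz $g_0$ even when the potentials are smooth and $g_0$ is close to a flat metric. At this regularity a geodesic need not be determined by its initial direction, so the usual ray transform is not available. Lipschitz continuity is also the limit of unique continuation on the H\"older scale \cite{Mi}. Below it, local boundary data can fail to determine a conformal factor \cite{DKN}.

Both theorems follow from a result on a cylinder. Write $T=\R\times M_0$ and $N=(-2,2)\times M_0$, and denote the Euclidean coordinate of $x=(x_1,x')$ also by $t$. From now on $\Delta$, $\nabla$, $\dv$ and $\dd V$ refer to $e\oplus g_0$, and $p$ is the exponent in Theorem \ref{thm_potential}. Consider
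$$
P_j=-\Delta+X_j\cdot\nabla+q_j,\qquad \cS_j=\{u\in H^1(N)\,;\ P_ju=0\},\qquad j=1,2,
$$
where the vector fields $X_j\in L^\infty$ and the functions $q_j\in L^p$ are complex valued and vanish for $|t|>1$.

\begin{thm}\label{thm_cylinder}
Assume that $\cS_1$ and $\cS_2$ have the same restrictions to $\{|t|>1\}$. Then there is a measurable function $m$, nonzero almost everywhere and equal to $1$ for $|t|>1$, such that $\cS_2=m\cS_1$. If $X_1=X_2$, then $q_1=q_2$. If $q_1=q_2=0$, then $X_1=X_2$.
\end{thm}

The proof studies the operator $R:\cS_1\to\cS_2$ which preserves the values for $|t|>1$. It has three steps. First, Carleman estimates show that $R$ is bounded with respect to all the weights $\e^{-\tau t}$, $\tau\in\R$. This produces a kernel $K(x,y)$ on $\{x_1\neq y_1\}$ which solves one equation in each variable. Second, a removable singularity theorem shows that, away from the diagonal, singularities of $K$ cannot appear as $t$ increases. There are none for $t<-1$, so $K$ is singular only on the diagonal. Third, the jump of $K$ across $\{x_1=y_1\}$ is an operator of order less than one. Being local, it is a multiplication operator, and it represents $R$.

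Mixed Green kernels, and their continuation by a pair of Carleman weights, come from the recent work on smooth metrics \cite{O1,CJLT1}; see in particular \cite[Section 3]{CJLT1}. There the kernel is continued across pseudoconvex hypersurfaces and then estimated on shrinking spheres. Here the limiting weight confines the singularities to one hypersurface from the start. This leaves so much freedom in the choice of the remaining weights that the errors from a Lipschitz metric can be absorbed. The comparison of solutions with equal Cauchy data is also the basis of \cite{LLS}. Our Carleman estimates combine the spectral cluster method of \cite{DKSa} with the function spaces of \cite{HT,H} and the convexification of \cite{KSU,CR}.

\begin{remark}
The product structure and the use of full data are essential to the first step. We do not settle the Calder\'on problem for general Lipschitz metrics. The exponent for $n\geq7$ reflects the loss in the spectral cluster estimates for Lipschitz metrics, and we do not claim that it is optimal.
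\end{remark}

Section \ref{sec_carleman} contains the Carleman estimates. In Section \ref{sec_kernel} we construct the kernel and estimate its jump. The theorems are proved in Section \ref{sec_recover}, assuming the removable singularity result, which is established in Section \ref{sec_removable}. Two appendices deal with spectral clusters and with boundary determination.

\section{$L^p$ Carleman estimates}\label{sec_carleman}

In this section $P$ is any operator
$$
Pu=-\Delta u+X\cdot\nabla u-\dv(X'u)+qu,\qquad X,X'\in L^\infty(T),\quad q\in L^p(T).
$$
Pairings are bilinear and use $\dd V$, so the transpose $P^t$ has the same form. Put
$$
\frac1r=\frac12-\frac1{2p},\qquad r_0=\frac{2n}{n-2},\qquad A=(1-\Delta_{g_0})^{1/2},\qquad L=1-\Delta=A^2-\partial_t^2 .
$$
Then $2<r\leq r_0$ and $1/r'=1/r+1/p$. For $1\leq\mu\leq\lambda$, let $\Pi(\lambda,\mu)$ be the norm of the projection $1_{[\lambda-\mu,\lambda+\mu]}(A)$ from $L^2(M_0)$ to $L^r(M_0)$. In Appendix \ref{app_clusters} we show that
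\begin{equation}\label{clusters}
\sum_{\mu\text{ dyadic},\ 1\leq\mu\leq\lambda}\mu^{-1/r}\,\Pi(\lambda,\mu)\lesssim\lambda^{1/2}.
\end{equation}

For $\tau\geq1$ and $1/\tau\leq\delta\leq1$ we equip $H^1(T)$ with the norm
$$
\norm v_Y=\norm v_{L^r}+(\tau/\delta)^{1/2}\norm v_{L^2}+(\tau\delta)^{-1/2}\norm{\nabla v}_{L^2},
$$
and $H^{-1}(T)$ with the dual norm $Y'$. We also write $\br\tau=1+|\tau|$ and
$$
\omega_\tau=\br\tau^{-1/2}\log^{1/2}(2+|\tau|).
$$

\begin{lemma}\label{lem_free}
If $v\in H^1(T)$ is supported where $t$ lies in an interval of length $10\delta$, then, uniformly in $\tau$ and $\delta$,
$$
\norm v_Y+\omega_\tau^{-1}\sup_t\norm{v(t)}_{L^2(M_0)}\lesssim\norm{\e^{\mp\tau t}L\e^{\pm\tau t}v}_{Y'}.
$$
\end{lemma}

\begin{proof}
By reflection it suffices to take the upper signs. Let $\lambda_j$ be the eigenvalues of $A$, and let $\hat v_j(\xi)$ be the Fourier transform in $t$ of the $j$th coefficient of $v$ in an orthonormal eigenbasis. The conjugated operator multiplies $\hat v_j$ by $\sigma_j(\xi)=\lambda_j^2-(\tau+i\xi)^2$, and
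$$
|\sigma_j(\xi)|\simeq(|\lambda_j-\tau|+|\xi|)(\lambda_j+\tau+|\xi|).
$$
Set $\norm v_{\cB}^2=\sum_j\int(|\sigma_j|+\tau/\delta)|\hat v_j|^2\,\dd\xi$.

The support condition gives $|\hat v_j(\xi)|^2\lesssim\delta\norm{\hat v_j}_{L^2}^2$. Hence, for a small absolute constant $c$, at least half of $\int|\hat v_j|^2$ comes from $|\xi|\geq c/\delta$, where $|\sigma_j|\gtrsim\tau/\delta$. It follows that
$$
\norm v_\cB^2\lesssim\sum_j\int\frac{|\sigma_j\hat v_j|^2}{|\sigma_j|+\tau/\delta}\,\dd\xi\simeq\norm{\e^{-\tau t}L\e^{\tau t}v}_{\cB'}^2 .
$$
It remains to bound the left side of the lemma by $\norm v_\cB$ for all $v\in H^1(T)$, since this also gives $\norm F_{\cB'}\lesssim\norm F_{Y'}$.

The two $L^2$ terms are bounded because $\xi^2+\lambda_j^2\lesssim|\sigma_j|+\tau^2$ and $\tau\delta\geq1$. The supremum is bounded by the Cauchy-Schwarz inequality, because $\int(|\sigma_j|+\tau)^{-1}\dd\xi\lesssim\omega_\tau^2$. For the $L^r$ norm, let $v_\mu$ be the part of $v$ where $\mu/2<1+|\xi|+|\lambda_j-\tau|\leq\mu$, for dyadic $\mu\leq\tau$. Bernstein's inequality in $t$ gives
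$$
\norm{v_\mu}_{L^r}\lesssim\Pi(\tau,\mu)\,\mu^{1/2-1/r}\norm{v_\mu}_{L^2}\lesssim\Pi(\tau,\mu)\,\mu^{-1/r}\tau^{-1/2}\norm v_\cB ,
$$
and we sum using \eqref{clusters}. On the remaining frequencies $|\sigma_j|+\tau\gtrsim\xi^2+\lambda_j^2$, and Sobolev embedding applies.
\end{proof}

In the next statement, and in Section \ref{sec_kernel}, $Y$ has the parameters $\br\tau$ and $\delta=1$. Functions in $H^1_0(N)$ are extended by zero to $T$.

\begin{prop}\label{prop_linear}
For all $\tau\in\R$ and $w\in H^1_0(N)$, with a constant independent of $\tau$,
$$
\norm{\e^{-\tau t}w}_Y+\omega_\tau^{-1}\sup_t\norm{\e^{-\tau t}w(t)}_{L^2(M_0)}\lesssim\norm{\e^{-\tau t}Pw}_{Y'}.
$$
\end{prop}

\begin{proof}
By reflection and equivalence of norms, we may assume that $\tau$ is large and positive. We first use a small parameter $\delta$. For an affine function $\ell$ with $|\nabla\ell|\simeq\tau$ and a set $E$, let
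$$
\norm w_{\ell,E}=\norm{\e^\ell w}_{L^r(E)}+(\tau/\delta)^{1/2}\norm{\e^\ell w}_{L^2(E)}+(\tau\delta)^{-1/2}\norm{\e^\ell\nabla w}_{L^2(E)}.
$$
Then $\norm w_{\ell,T}\simeq\norm{\e^\ell w}_Y$, and by duality
\begin{multline}\label{dual}
\norm{\e^\ell(F_0+F_1+\dv F_2)}_{Y'}\\
\lesssim\norm{\e^\ell F_0}_{L^{r'}}+(\delta/\tau)^{1/2}\norm{\e^\ell F_1}_{L^2}+(\tau\delta)^{1/2}\norm{\e^\ell F_2}_{L^2}.
\end{multline}
Let $k$ be a large constant and $\Phi=-\tau t+kt^2/\delta^2$. For $z\in\R$ put
$$
\ell_z=\Phi-k|t-z|^2/\delta^2,\qquad B(z,\rho)=\{|t-z|<\rho\},\qquad \cN=\sup_z\norm w_{\ell_z,B(z,\delta)}.
$$
The function $\ell_z$ is affine, and only bounded $z$ contribute to $\cN$. The set $D_z=B(z,2\delta)\setminus B(z,\delta)$ is covered by boundedly many sets $B(z',\delta/2)$, and $\ell_z\leq\ell_{z'}-3k/4$ on $D_z\cap B(z',\delta/2)$. Thus $\norm w_{\ell_z,D_z}\lesssim\e^{-3k/4}\cN$.

Take smooth cutoffs $\chi_z$ supported in $B(z,2\delta)$, equal to $1$ on $B(z,\delta)$, with $|\nabla\chi_z|\lesssim1/\delta$. We have
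$$
L(\chi_zw)=\chi_zPw+\chi_z(L-P)w-\nabla\chi_z\cdot\nabla w-\dv(w\nabla\chi_z).
$$
By \eqref{dual}, after multiplication by $\e^{\ell_z}$ the last two terms have $Y'$ norm $\lesssim\norm w_{\ell_z,D_z}$. The second term has norm $\lesssim\eta\norm w_{\ell_z,B(z,2\delta)}$, where
$$
\eta=\delta(\norm X_{L^\infty}+\norm{X'}_{L^\infty})+\sup_z\norm{q-1}_{L^p(B(z,2\delta))}.
$$
Lemma \ref{lem_free} now gives
\begin{equation}\label{glue}
\cN\lesssim\sup_z\norm{\e^{\ell_z}\chi_zPw}_{Y'}+(\e^{-3k/4}+\eta)\,\cN ,
\end{equation}
provided that $\tau$ is large in terms of $k$ and $\delta$. Fix $k$ large and $\delta$ small, so that the last term is absorbed. For bounded $z$ the functions $\ell_z+\tau t$ are bounded in $C^1$ on bounded sets, independently of $\tau$. So \eqref{glue} is the asserted estimate for $\norm{\e^{-\tau t}w}_Y$. Finally $\norm{\e^{-\tau t}(L-P)w}_{Y'}\lesssim\norm{\e^{-\tau t}w}_Y$, and Lemma \ref{lem_free} with $\delta=1$ bounds the supremum.
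\end{proof}

We also need a local estimate for a family of nonlinear weights. It is important that $\kappa_0$ below does not depend on $b$.

\begin{prop}\label{prop_local}
Fix smooth coordinates $x$ centered at a point of $T$, in which the metric is the identity at $0$. There is $\kappa_0>0$ with the following property. For $\kappa\geq\kappa_0$ and $a,b\in\R^n$ with $1/2\leq|a|\leq2$, there are a neighborhood $V$ of $0$ and a smooth real function
$$
\phi(x)=a\cdot x+2(a\cdot x)(b\cdot x)+(\kappa-a\cdot b)|x|^2+O(|x|^3)
$$
such that
\begin{equation}\label{local}
\norm{\e^{\tau\phi}w}_{H^1}\leq C\tau^C\norm{\e^{\tau\phi}Pw}_{H^{-1}}
\end{equation}
for $\tau\geq1$ and all $w\in H^1$ with compact support in $V$.
\end{prop}

\begin{proof}
Consider the M\"obius transformation
$$
\Psi(x)=\frac{x-|x|^2b}{1-2b\cdot x+|b|^2|x|^2}=x+2(b\cdot x)x-|x|^2b+O(|x|^3),
$$
and set $\phi=a\cdot\Psi+\kappa|\Psi|^2$. This function has the stated expansion. The differential of $\Psi$ is a positive multiple of a smooth orthogonal matrix $O(x)$, and $\dd\Psi(0)=I$. Let $H_0$ be the inverse of the metric matrix and let $C_0\geq1$ bound its Lipschitz constant. Use $\Psi$ as new coordinates, again called $x$. Up to a positive Lipschitz factor, $P$ becomes the Euclidean operator $-\dv(H\nabla\,\cdot\,)$ plus lower order terms of the same type as before, where
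$$
H=I+O(H_0-I)O^t .
$$
Since $H_0(0)=I$, the Lipschitz constant of $H$ is at most $2C_0$ on a small neighborhood $V$ of $0$, whatever $b$ is. We shrink $V$ so that $I/2\leq H\leq2I$ and $|x|<1/(16\kappa)$ there.

We now repeat the proof of \eqref{glue} with $p=n/2$, $r=r_0$, Euclidean balls $B(z,\rho)\subseteq\R^n$, and
$$
\Phi=\tau(a\cdot x+\kappa|x|^2),\qquad\delta^2=\frac k{\kappa\tau},\qquad\ell_z=\Phi-k|x-z|^2/\delta^2 .
$$
On $B(z,2\delta)$ we replace $L$ by $1-\dv(H(z)\nabla\,\cdot\,)$. After a linear change of variables, Lemma \ref{lem_free} for a flat torus $M_0$ applies to this operator and the weight $\ell_z$, with constants depending only on $n$. The only new error is $\chi_z\dv((H-H(z))\nabla w)$. By \eqref{dual} it adds $O(C_0\tau\delta^2)=O(C_0k/\kappa)$ to $\eta$. The other terms in $\eta$ tend to zero as $\tau\to\infty$. Choose $k$ depending on $n$, and then $\kappa_0$ depending on $k$ and $C_0$. For large $\tau$ the last term of \eqref{glue} is again absorbed.

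We have $|\ell_z-\tau\phi|\leq4k$ on $B(z,2\delta)$, and $O(\tau^{n/2})$ balls cover $V$. This proves \eqref{local} for large $\tau$, and hence for $\tau\geq1$.
\end{proof}

Proposition \ref{prop_local} implies unique continuation from open sets for $H^1_{\rm loc}$ solutions of $Pw=0$. Indeed, suppose that $w$ vanishes in a ball whose boundary contains $0$. Then $a\cdot x\leq C|x|^2$ on $\supp w$ for some unit vector $a$. If $b$ is a large positive multiple of $a$, then $\phi\leq-|x|^2$ on $\supp w$ near $0$. Applying \eqref{local} to a cutoff of $w$ and letting $\tau\to\infty$ shows that $w=0$ near $0$.

\section{The mixed Green kernel}\label{sec_kernel}

We assume the hypothesis of Theorem \ref{thm_cylinder}. For $u\in\cS_1$, let $Ru\in\cS_2$ be the solution which equals $u$ for $|t|>1$. It is unique by Proposition \ref{prop_linear}, so $R$ is a linear bijection. Put $Q=1+|q_1|+|q_2|$ and
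$$
S_\tau(u)=\norm{Q\e^{-\tau t}u}_{L^{r'}(N)}+\br\tau^{-1/2}\norm{\e^{-\tau t}\nabla u}_{L^2(N)}.
$$
The function $Ru-u$ has compact support in $N$, and $P_2(Ru-u)=(P_1-P_2)u$. Proposition \ref{prop_linear} and \eqref{dual} therefore give, for all real $\tau$,
\begin{gather}
\norm{\e^{-\tau t}Ru}_{H^1(N)}\lesssim\br\tau^C\norm{\e^{-\tau t}u}_{H^1(N)},\label{Rcrude}\\
\sup_t\norm{\e^{-\tau t}(Ru-u)(t)}_{L^2(M_0)}\lesssim\omega_\tau S_\tau(u).\label{Rsharp}
\end{gather}
The following is immediate from \eqref{Rcrude}.

\begin{lemma}\label{lem_decay}
Let $u_\tau\in\cS_1$, and suppose that $\norm{\e^{-\tau(t-t_0)}u_\tau}_{H^1(N)}$ grows at most polynomially as $\tau\to+\infty$. Then $Ru_\tau\to0$ exponentially fast in $H^1_{\rm loc}(\{t<t_0\})$. The same holds with $\tau\to-\infty$ and $\{t>t_0\}$.
\end{lemma}

Proposition \ref{prop_linear} for $P_1^t$ and the Hahn-Banach theorem show that, for $F\in H^{-1}(T)$, there is $W$ with
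\begin{equation}\label{solve}
P_1W=F\ \text{ in }N,\qquad\norm{\e^{-\tau t}W}_Y\lesssim\norm{\e^{-\tau t}F}_{Y'}.
\end{equation}
The same argument with Hilbert norms gives, for $\tau\in\Z$, linear right inverses $G_\tau:H^{-1}(T)\to H^1(N)$ of $P_1$ satisfying
$$
\norm{\e^{-\tau t}G_\tau F}_{H^1(N)}\lesssim\br\tau^C\norm{\e^{-\tau t}F}_{H^{-1}(N)} .
$$
The operator $P_1:H^1_0(N)\to H^{-1}(T)$ is bounded below, so it has a bounded left inverse $G'$. Replacing $G_0$ by $G'+G_0(1-P_1G')$, we may assume that $G_0P_1\psi=\psi$ for $\psi\in H^1_0(N)$.

\begin{definition}
A distribution $K(x,y)$ on an open subset of $N\times N$ is a \emph{bisolution} if every point of this set has a neighborhood $V\times W$ on which $K$ is the kernel of a continuous operator $H^{-1}_{\rm comp}(V)\to H^1_{\rm loc}(W)$, and
$$
P_2KF=0,\qquad KP_1\psi=0\qquad\text{in }W
$$
for all $F\in H^{-1}_{\rm comp}(V)$ and $\psi\in H^1_{\rm comp}(V)$.
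\end{definition}

By partitions of unity, these properties then hold on every product set in the domain of $K$. A bisolution on a connected set which vanishes on a nonempty open subset vanishes identically. This follows from unique continuation for $P_2$ in $y$ and for $P_1^t$ in $x$.

For $F\in H^{-1}_{\rm comp}(N)$ we have $G_0F-G_\tau F\in\cS_1$, and we define
\begin{equation}\label{defK}
KF=\begin{cases}\displaystyle\lim_{\tau\to+\infty}R(G_0F-G_\tau F)&\text{on }\{t<t_0\},\text{ if }\supp F\subseteq\{t\geq t_0\},\\[4pt]
\displaystyle\lim_{\tau\to-\infty}R(G_0F-G_\tau F)&\text{on }\{t>t_0\},\text{ if }\supp F\subseteq\{t\leq t_0\}.\end{cases}
\end{equation}

\begin{prop}\label{prop_kernel}
Formula \eqref{defK} defines a bisolution on $\{x_1\neq y_1\}$. It extends as a bisolution to all points with $x\neq y$ and $|y_1|>1$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem_decay} to $u_\tau=G_\tau F-G_{\tau+1}F$. It shows that the limits exist in $H^1_{\rm loc}$, with bounds in terms of $\norm F_{H^{-1}}$, and they solve $P_2KF=0$. If $F=P_1\psi$, with $\psi$ supported on the relevant side of $\{t=t_0\}$, then $G_0F-G_\tau F=\psi-G_\tau P_1\psi$ itself satisfies the hypothesis of the lemma. Thus $KP_1\psi=0$.

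For $|t|>1$ we have $Ru=u$. Also $G_\tau F\to0$ on the sets appearing in \eqref{defK}. Hence $K$ agrees with the kernel of $G_0$ for $|y_1|>1$. That kernel is a bisolution on $\{x\neq y,\ |y_1|>1\}$, because $G_0$ is a two-sided inverse of $P_1$ and $P_1=P_2$ for $|t|>1$.
\end{proof}

We next define the jump across a slice $\{t=t_0\}$. By the Lebesgue differentiation theorem, almost every $t_0\in(-2,2)$ satisfies
\begin{equation}\label{good}
\sup_{\rho>0}\ \rho^{-1}\int_{N\cap\{|t-t_0|<\rho\}}Q^p\,\dd V<\infty .
\end{equation}
Fix such a $t_0$, on which constants may now depend, and translate the coordinate so that $t_0=0$. This multiplies each weight $\e^{-\tau t}$ by a constant and does not affect the estimates above. Let $N_\pm=N\cap\{\pm t>0\}$.

A \emph{broken solution with jump} $(f,h)\in H^1(M_0)\times L^2(M_0)$ is a function $U\in H^1(N_+\cup N_-)$ such that $U(0+)-U(0-)=f$ and
$$
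\int_{N_+\cup N_-}\big(\nabla U\cdot\nabla\zeta+(X_1\cdot\nabla U+q_1U)\zeta\big)\,\dd V=-\int_{M_0}h\,\zeta(0)\,\dd V_{g_0}
$$
for all $\zeta\in H^1_0(N)$. Gradients of such functions are always taken on $N_+\cup N_-$. Two broken solutions with the same jump differ by an element of $\cS_1$. A family $(U_\tau)_{\tau\in\Z}$ of broken solutions with a common jump is \emph{temperate} if $\norm{\e^{-\tau t}U_\tau}_{H^1(N_+\cup N_-)}$ grows at most polynomially. By Lemma \ref{lem_decay}, the limits
\begin{equation}\label{upm}
u_-=\lim_{\tau\to+\infty}R(U_0-U_\tau)\ \text{ on }N_-,\qquad u_+=\lim_{\tau\to-\infty}R(U_0-U_\tau)\ \text{ on }N_+
\end{equation}
then exist in $H^1_{\rm loc}$.

\begin{lemma}\label{lem_family}
There is $s\in(0,1)$ such that every $(f,h)\in H^1(M_0)\times L^2(M_0)$ is the jump of a temperate family with
$$
\sum_{\tau\in\Z}\omega_\tau S_\tau(U_\tau)\lesssim\norm f_{H^s}+\norm h_{H^{s-1}}.
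$$
\end{lemma}

\begin{proof}
Put $f^\pm=(f\pm A^{-1}h)/2$. If $\nu\in\R$ and $|\nu|$ is an eigenvalue of $A$, let $f_\nu$ be the projection of $f^{\operatorname{sgn}\nu}$ to the corresponding eigenspace. Then $\sum f_\nu=f$ and $\sum\nu f_\nu=h$. Therefore
$$
U^0_\tau=1_{t>0}\sum_{\nu\leq\tau}\e^{\nu t}f_\nu-1_{t<0}\sum_{\nu>\tau}\e^{\nu t}f_\nu
$$
is a temperate family with jump $(f,h)$ for the operator $L$ in place of $P_1$. Use \eqref{solve} to solve $P_1W_\tau=-X_1\cdot\nabla U^0_\tau-(q_1-1)U^0_\tau$ in $N$. By H\"older's inequality and \eqref{dual},
$$
S_\tau(W_\tau)\lesssim\norm{\e^{-\tau t}W_\tau}_Y\lesssim S_\tau(U^0_\tau).
$$
We take $U_\tau=U^0_\tau+W_\tau$, and it remains to estimate $\sum\omega_\tau S_\tau(U^0_\tau)$.

Let $s_0=\max(1/2,1-1/p)$. Suppose first that only values $\lambda\leq\nu<2\lambda$ occur, where $\lambda\geq1$, and that $\sum\norm{f_\nu}_{L^2}^2=1$. We claim that
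\begin{equation}\label{block}
\sum_\tau\omega_\tau S_\tau(U^0_\tau)\leq C_\eps\lambda^{s_0+\eps}\qquad\text{for every }\eps>0 .
\end{equation}
Negative $\nu$ are treated symmetrically. Summation over dyadic $\lambda$ then proves the lemma for any $s\in(s_0,1)$.

For dyadic $\mu\geq1$, let $v$ be the part of $\e^{-\tau t}U^0_\tau$ where $\mu/2<1+|\nu-\tau|\leq\mu$. Let $c_{\tau,\mu}^2$ be the sum of $\norm{f_\nu}_{L^2}^2$ over these $\nu$, and put $\mu_*=\min(\mu,\lambda)$. The spectrum of $v(t)$ lies in an interval of length $\lesssim\mu_*$ inside $[\lambda,2\lambda]$. By orthogonality and \eqref{clusters}, we have on $N$
$$
\norm{v(t)}_{L^2}\lesssim\e^{-\mu|t|/2}c_{\tau,\mu},\qquad\norm{v(t)}_{L^r}\lesssim\lambda^{1/2}\mu_*^{1/r}\e^{-\mu|t|/2}c_{\tau,\mu}.
$$
Condition \eqref{good} gives $\norm{\e^{-\mu|t|/4}Q}_{L^p(N)}\lesssim\mu^{-1/p}$. The gradient acting on $U^0_\tau$ costs a factor $\lambda$ in $L^2$. Hence
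\begin{equation}\label{Sbound}
S_\tau(U^0_\tau)\lesssim\sum_\mu c_{\tau,\mu}\Big(\lambda^{1/2}\mu^{-1/p}(\mu_*/\mu)^{1/r}+\lambda\br\tau^{-1/2}\mu^{-1/2}\Big).
\end{equation}
If $\tau\notin[\lambda/2,4\lambda]$, only $\mu\simeq\lambda+|\tau|$ occurs. Since $1/p+1/r>1/2$, these $\tau$ contribute $O(\lambda^{1-1/p+\eps}+\lambda^{1/2+\eps})$ to \eqref{block}. If $\tau\in[\lambda/2,4\lambda]$, then $\mu\lesssim\lambda$. We have $\sum_\tau c_{\tau,\mu}^2\lesssim\mu$, so the sum of $c_{\tau,\mu}$ over these $\tau$ is $O((\lambda\mu)^{1/2})$. By \eqref{Sbound} their contribution is at most a constant times
$$
\lambda^{1/2}\log^{1/2}(2+\lambda)\sum_{\mu\lesssim\lambda}(\mu^{1/2-1/p}+1)\lesssim\lambda^{s_0+\eps}.
$$
This proves \eqref{block}.
\end{proof}

\begin{prop}\label{prop_jump}
For every temperate family, the functions \eqref{upm} have limits $u_\pm(0\pm)$ in $L^2(M_0)$. The difference
$$
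J(f,h)=u_+(0+)-u_-(0-)
$$
depends only on the jump $(f,h)$, is linear in it, and satisfies
\begin{equation}\label{Jbound}
\norm{J(f,h)}_{L^2}\lesssim\norm f_{H^s}+\norm h_{H^{s-1}} .
\end{equation}
\end{prop}

\begin{proof}
If $(U_\tau)$ is replaced by another temperate family $(U'_\tau)$ with the same jump, Lemma \ref{lem_decay} shows that both $u_+$ and $u_-$ change by $R(U_0'-U_0)\in H^1(N)$. This affects neither the existence of the limits nor their difference. So we may use the family of Lemma \ref{lem_family}. Put $d_\tau=U_\tau-U_{\tau+1}\in\cS_1$. Since $U_\tau\to0$ on $N_\mp$ as $\tau\to\pm\infty$,
$$
u_-=U_0+\sum_{\tau\geq0}(Rd_\tau-d_\tau)\ \text{ on }N_-,\qquad u_+=U_0-\sum_{\tau<0}(Rd_\tau-d_\tau)\ \text{ on }N_+ .
$$
In each case $\e^{-\tau t}\geq1$, and $S_\tau(d_\tau)\lesssim S_\tau(U_\tau)+S_{\tau+1}(U_{\tau+1})$. By \eqref{Rsharp} and Lemma \ref{lem_family}, both series converge in $L^2(M_0)$ uniformly up to $t=0$, and their sums are bounded by the right side of \eqref{Jbound}. The jump of $U_0$ is $f$, so \eqref{Jbound} follows. Linearity is clear from \eqref{upm}.
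\end{proof}

\section{Recovering the coefficients}\label{sec_recover}

Proposition \ref{prop_removable} below states that $K$ extends as a bisolution to $\{x\neq y\}$. We use it now to identify $J$.

\begin{lemma}\label{lem_mult}
There is $m_0\in L^2(M_0)$ such that $J(f,h)=m_0f$ for all $(f,h)\in H^1(M_0)\times L^2(M_0)$.
\end{lemma}

\begin{proof}
Let $f$ and $h$ be smooth, and let $\psi=\chi(t)(f+th)\in C^\infty_0(N)$, where $\chi=1$ near $0$. Since $g_0$ is Lipschitz, $F_\pm=1_{N_\pm}P_1\psi$ belongs to $L^p$, and hence to $H^{-1}_{\rm comp}(N)$. The formulas
$$
U_\tau=1_{N_+}\psi-G_\tau F_+\quad(\tau\geq0),\qquad U_\tau=-1_{N_-}\psi+G_\tau F_-\quad(\tau\leq0)
$$
agree at $\tau=0$, because $G_0P_1\psi=\psi$. They define a temperate family with jump $(f,h)$. Comparing \eqref{upm} with \eqref{defK}, we find $u_-=-KF_+$ and $u_+=KF_-$.

Let $y'\notin\supp f\cup\supp h$, and choose disjoint neighborhoods $V$ of $\supp\psi$ and $W$ of $(0,y')$. Then $K$ is a bisolution on $V\times W$. In $W$ we therefore have $KF_\pm\in H^1_{\rm loc}$ and $KF_++KF_-=KP_1\psi=0$. Thus $u_+$ and $u_-$ are restrictions of one function in $H^1_{\rm loc}(W)$, and $J(f,h)=0$ near $y'$.

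It follows that the operators $J(\,\cdot\,,0)$ and $J(0,\,\cdot\,)$ have Schwartz kernels supported on the diagonal. Locally each is a finite sum $\sum a_\alpha\partial^\alpha$ with distribution coefficients \cite[Theorem 5.2.3]{Ho}. Apply it to $\chi_0(x')\e^{i\xi\cdot x'}$, where $\chi_0$ is a cutoff in a chart. On an open set where $\chi_0=1$, \eqref{Jbound} shows that the polynomial $\sum a_\alpha(i\xi)^\alpha$ is $O(|\xi|^s)$ for the first operator and $O(|\xi|^{s-1})$ for the second. Since $s<1$, the first polynomial is constant in $\xi$ and the second is zero. This proves the lemma for smooth data, with $m_0=J(1,0)$. The general case follows from \eqref{Jbound} by taking approximations which converge almost everywhere.
\end{proof}

We also need sufficiently many solutions. The argument is the standard one based on Runge approximation.

\begin{lemma}\label{lem_jets}
For $j=1,2$ there is a sequence $u_k\in\cS_j$ such that, for almost every $x\in N$, the vectors $(u_k(x),\nabla u_k(x))$ span a space of dimension $n+1$.
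\end{lemma}

\begin{proof}
Let $B\Subset N$ be a small coordinate ball, and let $F\in L^2(B)$ annihilate $\cS_j$. The map $P_j:H^1(N)\to H^{-1}(N)$ is onto, as in \eqref{solve}. By the closed range theorem there is $w\in H^1_0(N)$ with $P_j^tw=F$ on $T$. Unique continuation gives $w=0$ outside $B$. So $w\in H^1_0(B)$, and $F$ annihilates all solutions in $H^1(B)$. Every such solution is therefore a limit of elements of $\cS_j$ in $L^2(B)$, and by Caccioppoli's inequality also in $H^1_{\rm loc}(B)$.

Take a dense sequence $(u_k)$ in $\cS_j$, and let $E$ be the set where the conclusion fails. Passing to subsequences which converge almost everywhere, we see that for any solutions $v_0,\dots,v_n\in H^1(B)$ the determinant of the vectors $(v_i,\nabla v_i)$ vanishes almost everywhere on $E\cap B$.

Suppose that $E$ has a density point. Let $B$ shrink to it, and rescale $B$ to the unit ball. Since $\norm{q_j}_{L^{n/2}(B)}\to0$, the rescaled operators converge in norm, as maps $H^1\to H^{-1}$, to a constant coefficient operator without lower order terms. The solutions with boundary values $1,x_1,\dots,x_n$ thus exist for small $B$ and converge in $H^1$ to these affine functions. Their determinant tends to a nonzero constant in measure, which is a contradiction.
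\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cylinder}]
Let $u\in\cS_1$. Almost every $t_0$ satisfies \eqref{good}, has $u(t_0)\in H^1(M_0)$, and is a Lebesgue point of $t\mapsto\partial_tu(t)\in L^2(M_0)$. Test the equation with $\zeta$ times a piecewise linear approximation of $1_{t>t_0}$. This shows that $1_{N_+}u$, and hence also $-1_{N_-}u$, is a broken solution with jump $(u(t_0),\partial_tu(t_0))$. Take $U_\tau=1_{N_+}u$ for $\tau\geq0$ and $U_\tau=-1_{N_-}u$ for $\tau<0$. This family is temperate, and it has $u_-=0$ and $u_+=Ru$. Lemma \ref{lem_mult} gives $Ru(t_0)=m_0u(t_0)$, where $m_0$ depends on $t_0$ but not on $u$. Writing $\tilde u=Ru$, we conclude that
\begin{equation}\label{cross}
u\tilde v=v\tilde u\quad\text{almost everywhere, for all }u,v\in\cS_1 .
\end{equation}
Differentiation gives
\begin{equation}\label{cross1}
u\nabla\tilde v+\tilde v\nabla u=v\nabla\tilde u+\tilde u\nabla v .
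\end{equation}
At almost every point, let $v$ be the first member of the sequence in Lemma \ref{lem_jets} that does not vanish there. Set $m=\tilde v/v$ and $Z=(\nabla\tilde v-m\nabla v)/v$ at that point. By \eqref{cross} and \eqref{cross1}, every $u\in\cS_1$ satisfies
\begin{equation}\label{mZ}
\tilde u=mu,\qquad\nabla\tilde u=m\nabla u+Zu\qquad\text{almost everywhere}.
\end{equation}
Thus $\cS_2=m\cS_1$, and $m=1$ for $|t|>1$. Lemma \ref{lem_jets} for $P_2$ shows that $m\neq0$ almost everywhere.

The rule $\dv(v\nabla w)=\nabla v\cdot\nabla w+v\Delta w$ holds in $L^1$ whenever $v,w\in H^1$ and $\Delta w\in L^{r_0'}$. So we may take the divergence of \eqref{cross1} and insert the equations and \eqref{mZ}. The terms symmetric in $u$ and $v$ cancel, leaving
$$
\big(m(X_2-X_1)-2Z\big)\cdot(u\nabla v-v\nabla u)=0 .
$$
By Lemma \ref{lem_jets}, $2Z=m(X_2-X_1)$ almost everywhere.

If $q_1=q_2=0$, then $R1=1$. Hence $m=1$ and $Z=0$ by \eqref{mZ}, and $X_1=X_2$. If $X_1=X_2$, then $Z=0$ and $v\nabla\tilde u=\tilde v\nabla u$. The divergence of this identity is $m(q_2-q_1)uv=0$, so $q_1=q_2$.
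\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_potential} and \ref{thm_conformal}]
After rescaling $t$, $g_0$ and $c$ by constants, we may assume $M\subseteq(-1,1)\times M_0$. With $\gamma=c^{(n-2)/2}$ we have
$$
\int_M(\br{\dd u,\dd\zeta}_g+qu\zeta)\,\dd V_g=\int_M\gamma(\nabla u\cdot\nabla\zeta+cqu\zeta)\,\dd V .
$$
Extend $\gamma$ to a positive Lipschitz function on $T$ which equals $1$ for $|t|\geq1$.

For Theorem \ref{thm_potential}, extend $q_j$ by zero and put $P_j=-\Delta-\nabla\log\gamma\cdot\nabla+cq_j$. Given $u\in\cS_1$, replace $u|_M$ by the solution for $q_2$ with the same Cauchy data. The traces and the weak normal derivatives match, so the result lies in $\cS_2$. The same holds with the indices reversed. Theorem \ref{thm_cylinder} gives $cq_1=cq_2$.

For Theorem \ref{thm_conformal}, Lemma \ref{lem_boundary} shows that $\tilde c=1$ on $\partial M$. So $\tilde c$ remains Lipschitz when extended by $1$. Put $\gamma_1=\gamma$, $\gamma_2=\tilde c^{(n-2)/2}\gamma$ and $P_j=-\Delta-\nabla\log\gamma_j\cdot\nabla$. The same gluing applies, and Theorem \ref{thm_cylinder} gives $\nabla\log\gamma_1=\nabla\log\gamma_2$. Hence $\tilde c=1$.
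\end{proof}

\section{Removable singularities}\label{sec_removable}

This section proves the extension property used in Lemma \ref{lem_mult}.

\begin{prop}\label{prop_removable}
The kernel $K$ extends as a bisolution to $\{(x,y)\in N\times N\,;\ x\neq y\}$.
\end{prop}

Let $\Sigma\subseteq\{x_1=y_1\}$ be the closed set of points having no neighborhood to which $K$ extends as a bisolution. Local extensions agree by unique continuation, so $K$ is a bisolution on the complement of $\Sigma$. The key fact is that $\Sigma$ cannot be touched from below, within $\{x_1=y_1\}$, by a smooth graph.

\begin{lemma}\label{lem_edge}
Take product coordinates $z=(x,y)$ centered at a point of $\{x_1=y_1\}$, in which the metric of each factor is the identity at $0$. Let $\alpha,\beta\in\R^{n-1}$ and $\ell(z)=x_1-\alpha\cdot x'-\beta\cdot y'$. If $\ell\geq-C_1|z|^2$ on $\Sigma$ near $0$ for some $C_1>0$, then $0\notin\Sigma$.
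\end{lemma}

\begin{proof}
\emph{Choice of weights.} For small $\theta>0$ put $a=(1,\theta\alpha)$ and $\tilde a=(-1-\theta,\theta\beta)$. With $e_1=(1,0)$ and real $k_1,k_2$, put
$$
b=k_1a+k_2e_1,\qquad\tilde b=-k_1\tilde a+k_2e_1 .
$$
On $\{x_1=y_1\}$ we have $a\cdot x+\tilde a\cdot y=-\theta\ell$ and $b\cdot x-\tilde b\cdot y=-k_1\theta\ell$. Consequently
\begin{equation}\label{cancel}
(a\cdot x)(b\cdot x)+(\tilde a\cdot y)(\tilde b\cdot y)=-\theta\ell\,(k_1a\cdot x+\tilde b\cdot y)
\end{equation}
there. The linear map $(k_1,k_2)\mapsto(a\cdot b,\tilde a\cdot\tilde b)$ has determinant
$$
|\tilde a|^2-(1+\theta)|a|^2=\theta+O(\theta^2).
$$
Fix $\theta$ so small that this is nonzero and $|a|,|\tilde a|\leq2$. Fix $\kappa$ for which Proposition \ref{prop_local} applies at both points. Then choose $k_1,k_2$ so that
$$
a\cdot b=\tilde a\cdot\tilde b=\kappa+2\theta C_1+2 .
$$
Let $\phi$ be the weight given by $(a,b)$ for $P_1^t$, and $\tilde\phi$ the weight given by $(\tilde a,\tilde b)$ for $P_2$. By \eqref{cancel}, on $\{x_1=y_1\}$ we have
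$$
\phi(x)+\tilde\phi(y)=-\theta\ell\,(1+O(|z|))-(2\theta C_1+2)|z|^2+O(|z|^3).
$$
Let $B_\rho$ and $\tilde B_\rho$ denote coordinate balls about $0$ in $x$ and $y$. Fix $\rho$ so small that the two estimates \eqref{local} hold in $B_{4\rho}\Subset N$ and $\tilde B_{4\rho}\Subset N$, and that
\begin{equation}\label{gap}
\phi(x)+\tilde\phi(y)\leq-|z|^2\quad\text{on }\Sigma\cap(B_{4\rho}\times\tilde B_{4\rho}).
\end{equation}
Choose balls $V\subseteq B_{\rho/2}$ and $W\subseteq\tilde B_{\rho/2}$ centered at $0$ on which $|\phi|,|\tilde\phi|<\rho^2/8$. Since $a,\tilde a\neq0$, there are balls $V'\subseteq V$, $W'\subseteq W$ and a number $\eps\in(0,\rho^2/4)$ such that
\begin{equation}\label{positive}
\inf_{V'}\phi+\inf_{W'}\tilde\phi>2\eps .
\end{equation}

\emph{Truncation of the kernel.} Take finite smooth partitions of unity $(\chi_i)$ and $(\tilde\chi_j)$ on the closures of $B_{3\rho}$ and $\tilde B_{3\rho}$. Let $K'=\sum\tilde\chi_jK\chi_i$, where the sum is over the pairs for which $\supp\chi_i\times\supp\tilde\chi_j$ does not meet $\Sigma$. This operator is bounded from $H^{-1}$ to $H^1$. If the partitions are fine enough, \eqref{gap} shows that $K'=K$ in $B_{3\rho}\times\tilde B_{3\rho}$ outside the set
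$$
\Sigma'=\{\phi(x)+\tilde\phi(y)\leq\eps-|z|^2\}.
$$
Within $B_{3\rho}\times\tilde B_{3\rho}$, the kernels of
$$
D_1=K'P_1:H^1\to H^1,\qquad D_2=P_2K':H^{-1}\to H^{-1}
$$
are thus supported in $\Sigma'$. Moreover $P_2D_1=D_2P_1$.

Consider $\e^{\tau\tilde\phi}D_i\e^{\tau\phi}$, $\tau\geq1$, with input and output localized by fixed cutoffs in $B_{3\rho}$ and $\tilde B_{3\rho}$. Split input and output by a sufficiently fine fixed partition of unity. Only the pieces whose supports meet $\Sigma'$ survive, and we obtain the norm bounds
\begin{equation}\label{Dbounds}
\begin{aligned}
&O(\e^{2\eps\tau})&&\text{in general},\\
&O(\e^{(2\eps-\rho^2)\tau})&&\text{if one cutoff vanishes on $B_\rho$, respectively $\tilde B_\rho$}.
\end{aligned}
\end{equation}

Let $\chi\in C_0^\infty(B_{2\rho})$ and $\tilde\chi\in C_0^\infty(\tilde B_{2\rho})$ equal $1$ near the closures of $B_\rho$ and $\tilde B_\rho$. If $u\in H^1(B_{3\rho})$ and $P_1u=0$, then
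$$
P_2(\tilde\chi D_1\chi u)=\tilde\chi D_2[P_1,\chi]u+[P_2,\tilde\chi]D_1\chi u .
$$
The second bound in \eqref{Dbounds} applies to both terms. Hence \eqref{local} for $P_2$ gives
\begin{equation}\label{small}
\norm{\e^{\tau\tilde\phi}\tilde\chi D_1\chi u}_{H^1}\lesssim\e^{-\rho^2\tau/2}\norm{\e^{-\tau\phi}u}_{H^1(B_{3\rho})}.
\end{equation}

\emph{Correction of the truncated kernel.} By \eqref{local} for $P_1^t$ and duality, $P_1$ has linear right inverses $\Gamma_\tau$ on $B_{3\rho}$, $\tau=1,2,\dots$, such that
$$
\norm{\e^{-\tau\phi}\Gamma_\tau F}_{H^1(B_{3\rho})}\lesssim\tau^C\norm{\e^{-\tau\phi}F}_{H^{-1}} .
$$
For $F$ supported in $V$, the right side is $O(\tau^C\e^{\rho^2\tau/8})\norm F_{H^{-1}}$. Apply \eqref{small} to $u=\Gamma_\tau F-\Gamma_{\tau+1}F$. Since $\tilde\phi>-\rho^2/8$ on $W$, we get $\norm{D_1\chi u}_{H^1(W)}\lesssim\tau^C\e^{-\rho^2\tau/4}\norm F_{H^{-1}}$. Therefore
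$$
EF=\lim_{\tau\to\infty}D_1\chi\Gamma_\tau F
$$
defines a continuous operator $H^{-1}_{\rm comp}(V)\to H^1(W)$.

For $\psi\in H^1_{\rm comp}(V)$, the same estimate applies to $u=\psi-\Gamma_\tau P_1\psi$. It shows that $EP_1\psi=D_1\psi=K'P_1\psi$ in $W$. Next,
$$
P_2D_1\chi\Gamma_\tau F=D_2F+D_2[P_1,\chi]\Gamma_\tau F ,
$$
and the last term tends to zero in $H^{-1}(W)$ by the second bound in \eqref{Dbounds}. So $P_2EF=P_2K'F$ in $W$. We have shown that $K'-E$ is a bisolution on $V\times W$.

The first bound in \eqref{Dbounds} and \eqref{positive} give $E=0$ on $V'\times W'$. This set does not meet $\Sigma'$, so $K'-E=K$ there. Finally, $(V\times W)\setminus\Sigma$ is connected. Indeed, the two parts of $V\times W$ on either side of $\{x_1=y_1\}$ are convex, and the points with $x'=y'=0$ and small negative $x_1=y_1$ lie outside $\Sigma$. By unique continuation, $K'-E=K$ on $(V\times W)\setminus\Sigma$. Thus $K$ extends to $V\times W$.
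\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_removable}]
Suppose that $\Sigma$ contains a point with $x'\neq y'$. Choose coordinates on $M_0$ centered at these two points, in which the closed unit balls are disjoint. By Proposition \ref{prop_kernel}, the part of $\Sigma$ where $|x'|\leq1$ and $|y'|\leq1$ lies in $\{|x_1|\leq1\}$, so it is compact. Minimize
$$
x_1+3(|x'|^2+|y'|^2)
$$
over this part. The minimum is at most $1$, whereas the function is at least $2$ if $|x'|=1$ or $|y'|=1$. A minimizer is therefore a local minimum of the function on $\Sigma$. After centering the coordinates at the minimizer and making linear changes in $x'$ and $y'$, the hypothesis of Lemma \ref{lem_edge} holds. So the minimizer does not belong to $\Sigma$, which is a contradiction.
\end{proof}

\appendix
\section{Spectral clusters}\label{app_clusters}

We prove \eqref{clusters}. The number $r_0$ is the Stein-Tomas exponent in dimension $n-1$. We use two theorems of Smith on the projection of $\sqrt{-\Delta_{g_0}}$ to $[\lambda,\lambda+1]$, $\lambda\geq1$. Its norm from $L^2$ to $L^{r_0}$ is $O(\lambda^{1/r_0})$ if $g_0\in C^{1,1}$ \cite{Sm1}, extending Sogge's bound for smooth metrics \cite{So}. The norm is $O(\lambda^{4/(3r_0)})$ if $g_0$ is Lipschitz \cite{Sm2}. Both results are recalled in \cite[Section 1]{KST}. They also hold for $A$, whose eigenvalues differ from those of $\sqrt{-\Delta_{g_0}}$ by at most $1$.

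Let $\Pi_0$ be defined like $\Pi$ with $r_0$ in place of $r$, and put
$$
a_\mu=\lambda^{-1/2}\mu^{-1/r_0}\Pi_0(\lambda,\mu).
$$
If $g_0\in C^{1,1}$, orthogonality gives
\begin{equation}\label{noloss}
\Pi_0(\lambda,\mu)\lesssim\lambda^{1/r_0}\mu^{1/2}.
\end{equation}
Then $a_\mu\lesssim(\mu/\lambda)^{1/n}$, and \eqref{clusters} holds with $r=r_0$.

Now let $g_0$ be Lipschitz. We claim that \eqref{noloss} still holds for $\mu\geq\lambda^{1/2}$. On $\R^{n-1}$, the Stein-Tomas theorem \cite{So} and the Cauchy-Schwarz inequality give
\begin{align*}
\norm h_{L^{r_0}}&\lesssim\int_0^\infty\rho^{1/r_0}\norm{\hat h}_{L^2(\{|\xi|=\rho\})}\,\dd\rho\\
&\lesssim\lambda^{1/r_0}\mu^{1/2}\big(\norm h_{L^2}+(\lambda\mu)^{-1}\norm{(\Delta_{\R^{n-1}}+\lambda^2)h}_{L^2}\big).
\end{align*}
Let $f$ be in the range of $1_{[\lambda-\mu,\lambda+\mu]}(A)$, with $\norm f_{L^2}=1$. Then $\norm{(\Delta_{g_0}+\lambda^2)f}_{L^2}\lesssim\lambda\mu$, and elliptic regularity gives $\norm f_{H^k}\lesssim\lambda^k$ for $k=1,2$. Take a partition of unity $(\chi_i)$ at scale $1/\mu$ with bounded overlap. Let $\Delta_i$ be the principal part of $\Delta_{g_0}$, in a chart, frozen at a point of $\supp\chi_i$. Then
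$$
\Big(\sum_i\norm{(\Delta_i+\lambda^2)\chi_if}_{L^2}^2\Big)^{1/2}\lesssim\lambda\mu+\lambda^2/\mu\lesssim\lambda\mu .
$$
Apply the Euclidean inequality to each $\chi_if$ and sum, using $\ell^2\subseteq\ell^{r_0}$. This proves the claim.

For $\lambda^{1/3}\leq\mu\leq\lambda^{1/2}$ we use $\Pi_0(\lambda,\mu)\leq\Pi_0(\lambda,\lambda^{1/2})$. For $\mu\leq\lambda^{1/3}$ we use Smith's Lipschitz bound and orthogonality. Altogether,
$$
a_\mu\lesssim\begin{cases}\lambda^{1/6-1/n}(\mu\lambda^{-1/3})^{1/n},&\mu\leq\lambda^{1/3},\\
\lambda^{1/12-2/(3n)}(\mu\lambda^{-1/3})^{-1/r_0},&\lambda^{1/3}\leq\mu\leq\lambda^{1/2},\\
(\mu/\lambda)^{1/n},&\lambda^{1/2}\leq\mu\leq\lambda .\end{cases}
$$
Both $1/6-1/n$ and $1/12-2/(3n)$ are at most $\sigma=\max(0,1/6-1/n)$. With $\theta=n/(2p)$ we have $1/r=\theta/r_0+(1-\theta)/2$, so $\Pi\leq\Pi_0^\theta$. Hence
$$
\lambda^{-1/2}\sum_\mu\mu^{-1/r}\Pi(\lambda,\mu)\leq\lambda^{-(1-\theta)/2}\sum_\mu a_\mu^\theta\lesssim\lambda^{\theta(\sigma+1/2)-1/2}.
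$$
The last exponent is zero, because $p=n(\sigma+1/2)$. This proves \eqref{clusters}.

\section{Boundary determination}\label{app_boundary}

The following well-known fact has a short variational proof.

\begin{lemma}\label{lem_boundary}
Let $\gamma_1,\gamma_2$ be positive continuous functions on $M$. If the forms $\int_M\gamma_j\nabla u\cdot\nabla\zeta\,\dd V$ have the same DN map, then $\gamma_1=\gamma_2$ on $\partial M$.
\end{lemma}

\begin{proof}
Let $x_0\in\partial M$. Take real functions $f_k$ of norm one in $H^{1/2}(\partial M)$ whose supports shrink to $x_0$. Let $u_k$ be the solution for $\gamma_2$ with boundary value $f_k$. Its energy is bounded above and below by positive constants. The $f_k$ tend to zero weakly, so $u_k\to0$ in $L^2(M)$. If $\chi$ is smooth and vanishes near $x_0$, then $\chi^2u_k\in H^1_0(M)$ for large $k$. Testing the equation with this function gives $\chi\nabla u_k\to0$ in $L^2$. By equality of the DN maps and the Dirichlet principle,
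$$
\int_M\gamma_2|\nabla u_k|^2\,\dd V\leq\int_M\gamma_1|\nabla u_k|^2\,\dd V=\frac{\gamma_1(x_0)}{\gamma_2(x_0)}\int_M\gamma_2|\nabla u_k|^2\,\dd V+o(1).
$$
Thus $\gamma_2(x_0)\leq\gamma_1(x_0)$, and the reverse inequality follows by symmetry.
\end{proof}

\end{document}
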